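\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\ks}{ks}

\begin{document}

\title[Aspherical Models for 4-Manifolds]{A Kan--Thurston Theorem for Simply Connected 4-Manifolds below the Bogomolov--Miyaoka--Yau Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $c<1/3$. We prove that, with finitely many exceptions, every closed simply connected $4$-manifold with $|\sigma|\le c\,b_2$ is the target of an integral homology equivalence from a closed aspherical $4$-manifold. The aspherical manifold is smooth when the Kirby--Siebenmann invariant vanishes.
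\end{abstract}

\section{Introduction}

Kan and Thurston \cite{KT} showed that every connected complex has the homology of an aspherical one. The corresponding problem for closed $4$-manifolds asks which of them have the homology of a closed aspherical $4$-manifold. The case of $S^4$ is Problem 4.17 in Kirby's list. Luo \cite{Luo} solved it rationally, and Ratcliffe--Tschantz \cite{RT} solved it integrally. Hyperbolic torus complements \cite{Iv,Sar} give further examples, all of signature zero.

Nonzero signature is harder to combine with control of the homology. Hyperbolization \cite{DJ} realizes every signature, but enlarges both $b_1$ and $b_2$. Fake projective planes have nonzero $H_1$. Di Cerbo--Golla \cite{DCG} proved that geometrically decomposable aspherical $4$-manifolds satisfy the Bogomolov--Miyaoka--Yau inequality $\chi\ge 3|\sigma|$; see also \cite{Edm}. Capovilla \cite{Cap} has announced aspherical manifolds with $\chi=\sigma$, which have $b_1>0$. We know of no example in the literature with $H_1=0$ and $\sigma\neq0$. In this paper we solve the problem for simply connected manifolds in every cone strictly inside the region $\chi\geq 3|\sigma|$, up to finitely many exceptions in each cone.

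More precisely, let $X$ be a closed oriented simply connected topological $4$-manifold. An \emph{aspherical model} for $X$ is a closed oriented aspherical $4$-manifold $M$ with a degree one map $M\to X$ that induces an isomorphism on integral homology. We write $\ks$ for the Kirby--Siebenmann invariant.

\begin{thm}\label{main1}
For every $c<1/3$ there is an $N$ with the following property. If $b_2(X)\ge N$ and $|\sigma(X)|\le c\,b_2(X)$, then $X$ has an aspherical model $M$ with $\ks(M)=\ks(X)$. If $\ks(X)=0$, then $M$ can be chosen smooth.
\end{thm}

The constant $1/3$ comes from the following result.

\begin{thm}\label{main2}
For every $c<1/3$ there is a closed smooth aspherical spin $4$-manifold $M$ with $H_1(M;\Z)=0$ and $\sigma(M)\ge c\,\chi(M)$.
\end{thm}

Theorem \ref{main1} does not settle the problem for all simply connected manifolds. It says nothing about $\CP^2$, the $K3$ surface, or definite forms. The inequality $\chi\ge|\sigma|$, which follows from the announced proof of the Singer conjecture in dimension four \cite{OAI}, does not exclude these cases. We use neither \cite{Cap} nor \cite{OAI}.

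Theorem \ref{main2} is an aspherical counterpart of the theorem of Roulleau--Urz\'ua \cite{RU} on Chern slopes of simply connected surfaces. Like them, we use cyclic covers branched over Hirzebruch's elliptic arrangement \cite{Hir}. Our covers have Euler characteristic of order $n^4$. The main point is that their integral first homology is carried by disjoint totally geodesic surfaces of total size $O(n^2)$. We kill it by fiber sums that preserve asphericity. Killing loops by sums along tori is modelled on Gompf's construction \cite{Gom}, with an aspherical torus exterior in place of the elliptic surface.

Section \ref{pre} collects the cutting and gluing operations. Section \ref{kill} shows how to kill the first homology carried by a surface, at a cost linear in its genus and self-intersection. Section \ref{sig} constructs the pieces that carry the signature and proves both theorems. Section \ref{app} gives examples.

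\section{Preliminaries}\label{pre}

Homology has integer coefficients. All $4$-manifolds are compact and oriented. They are smooth, except that one of them may contain in its interior a single copy of Freedman's contractible manifold $\Delta$ bounded by the Poincar\'e sphere \cite{Fr}. All submanifolds we use lie in the smooth part. The \emph{exterior} of a surface is the complement of an open tubular neighborhood.

\subsection{Blocks}

\begin{dfn}
A \emph{block} is a connected aspherical $4$-manifold, possibly closed, whose boundary components are aspherical and $\pi_1$-injective.
\end{dfn}

By Whitehead's theorem \cite[Theorem 3.1]{Edm}, a connected union of blocks along boundary components is a block, and each piece is $\pi_1$-injective in it. Both $\chi$ and $\sigma$ are additive under gluing along closed $3$-manifolds.

We also use the converse. Let $Y$ be a connected, two-sided, aspherical, $\pi_1$-injective hypersurface, properly embedded in an aspherical manifold $X$. Every lift of $Y$ separates the universal cover $\tilde X$. The components of the complement of all the lifts are contractible, by the van Kampen and Mayer--Vietoris theorems.

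\begin{lem}\label{drill1}
Let $X$ be a block. For $j=1,\dots,k$, let $Y_j\subset X$ be a hypersurface as above, and let $\Sigma_j\subset\operatorname{Int}Y_j$ be a closed connected oriented $\pi_1$-injective surface of positive genus. Suppose $Y_j\cap\Sigma_i=\emptyset$ for $i<j$. Then the $\Sigma_j$ have trivial normal bundles, and the exterior of their union is a block.
\end{lem}

\begin{proof}
The normal bundles are trivial because $\Sigma_j\subset Y_j$ and $Y_j\subset X$ are two-sided. A hypersurface that misses the earlier surfaces remains $\pi_1$-injective in their exterior. So we may assume $k=1$.

Let $\tilde Y$ and $\tilde\Sigma$ be the full preimages in $\tilde X$. The components of $\tilde X\setminus\tilde Y$ and of $\tilde Y\setminus\tilde\Sigma$ are contractible. Hence $\tilde X\setminus\tilde\Sigma$ is homotopy equivalent to a graph, with the former as vertices and the latter as edges. Thus $X\setminus\Sigma$ is aspherical.

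A meridian of $\tilde\Sigma$ runs once over each of two distinct edges, so it has infinite order. The meridian generates the kernel of $\pi_1(\Sigma\times S^1)\to\pi_1(X)$, so the new boundary component is $\pi_1$-injective. The old components are $\pi_1$-injective in the exterior because they are so in $X$.
\end{proof}

\begin{lem}\label{drill2}
Let $X$ be a closed Riemannian $4$-manifold of nonpositive curvature. The exterior of a disjoint union of closed totally geodesic surfaces in $X$ is a block.
\end{lem}

\begin{proof}
This is a standard Morse theory argument. The lifts of the surfaces form a locally finite disjoint family of complete totally geodesic planes in $\tilde X$. Take the distance function from a point $o$ on none of them. It has no critical points in $\tilde X\setminus\{o\}$. On each plane it has exactly one critical point, a nondegenerate minimum. Passing that point attaches one $1$-cell to the sublevel set in the complement of the planes \cite{GM}.

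The complement is therefore homotopy equivalent to a wedge of meridians, one for each plane. The surfaces are aspherical and $\pi_1$-injective, so we conclude as in Lemma \ref{drill1}.
\end{proof}

We will need one fact about $3$-manifolds, due to Myers \cite[Theorem 1.1]{My}. Let $N$ be a compact connected oriented $3$-manifold with no boundary spheres. Then every nonempty link in $N$ is homotopic to one whose exterior is irreducible with incompressible boundary. Any oriented circle bundle over such an exterior is a block.

\subsection{Fiber Sums along Tori}

\begin{dfn}
A \emph{plug} is a block $V$ with $\partial V=T^3$ such that $H_1(V)\cong\Z$ and $H_1(\partial V)\to H_1(V)$ is onto.
\end{dfn}

The kernel $A_V$ of this map is a summand of rank two. The linear torus in $\partial V$ that spans $A_V$ bounds an oriented hypersurface in $V$, dual to a generator of $H^1(V)$.

\begin{lem}\label{U}
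There is a smooth spin plug $U$ with $\chi(U)=2$ and $\sigma(U)=0$.
\end{lem}

\begin{proof}
Ivan\v si\'c \cite{Iv} found five disjoint tori in a smooth homotopy $4$-sphere whose complement is hyperbolic of finite volume. Their exterior is a block. Perform Fintushel--Stern knot surgery \cite{FS} on four of them. That is, replace each $T^2\times D^2$ by the product of $S^1$ with a trefoil exterior, sending the longitude of the knot to the meridian of the torus.

These products are blocks, and they map to $T^2\times D^2$ by homology equivalences that are the identity on the boundary. The result is therefore a homology $4$-sphere. Let $U$ be the exterior of the fifth torus in it.
\end{proof}

Spin structures on $T^3$ correspond bijectively to homomorphisms $\epsilon\colon H_1(T^3)\to\Z/2$. Here $\epsilon(v)=1$ exactly when a linear circle in the primitive class $v$, with its flat normal framing, inherits the bounding spin structure. A linear $2$-torus is a spin boundary exactly when $\epsilon$ is nonzero on it. Hence if $V$ is a spin plug, then $\epsilon|_{A_V}\neq0$. The two spin structures on $V$ realize the two extensions of $\epsilon|_{A_V}$ to $H_1(T^3)$.

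The next operation is a $4$-dimensional form of splicing. Compare \cite{Ma}, where a gluing of this kind is used for homology $S^1\times S^3$'s.

\begin{lem}\label{sum}
Let $T_1,\dots,T_k$ be disjoint tori with trivial normal bundles in a $4$-manifold $X$, and suppose that their exterior is a block. Let $a_i\in H_1(T_i)$ be primitive, and let $V_1,\dots,V_k$ be plugs. Then the neighborhoods of the $T_i$ can be replaced by the $V_i$ to give a block $X'$ with
\begin{gather*}
H_1(X')=H_1(X)/\langle a_1,\dots,a_k\rangle,\\
\chi(X')=\chi(X)+\textstyle\sum_i\chi(V_i),\qquad \sigma(X')=\sigma(X)+\textstyle\sum_i\sigma(V_i).
\end{gather*}
Suppose $X$ has a given spin structure and all the $V_i$ are spin. Then the gluings can be chosen so that this structure extends from the exterior over $X'$.
\end{lem}

\begin{proof}
Let $m_i$ be the meridian of $T_i$, and let $\tilde a_i$ be a push-off of $a_i$. Glue in $V_i$ by a linear map that takes $A_{V_i}$ onto $\langle m_i,\tilde a_i\rangle$. Choose its sign on a complementary summand so that the orientations match. Then $H_1(X')$ is the first homology of the exterior modulo all $m_i$ and $\tilde a_i$, which is the stated group. Additivity gives $\chi$ and $\sigma$.

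In the spin case $\epsilon(m_i)=1$, because $m_i$ bounds a normal disk. The group $GL(2,\Z)$ acts transitively on the nonzero homomorphisms $\Z^2\to\Z/2$. So we may choose the isomorphism $A_{V_i}\to\langle m_i,\tilde a_i\rangle$ to preserve $\epsilon$. One of the two spin structures on $V_i$ then matches on the whole boundary.
\end{proof}

\section{Killing the First Homology}\label{kill}

The main result of this section is the following. The manifold $X$ in it need not be spin.

\begin{prop}\label{killH1}
Let $X$ be a closed $4$-manifold. Let $\Sigma_1,\dots,\Sigma_k$, with $k\geq1$, be disjoint connected oriented surfaces in $X$, of genera $h_i\ge1$ and even self-intersections $e_i$. Suppose that their exterior is a block and that the groups $H_1(\Sigma_i)$ generate $H_1(X)$. Then there is a closed aspherical $4$-manifold $M$ with
\begin{equation}\label{cost}
H_1(M)=0,\qquad \sigma(M)=\sigma(X),\qquad \chi(M)=\chi(X)+\sum_i\bigl(12h_i+5|e_i|+20\bigr).
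\end{equation}
If $X$ is smooth or spin, so is $M$. Moreover $M$ contains a plug $V$ such that $\chi(V)=\chi(M)$, $\sigma(V)=\sigma(M)$, and $H_2(V)\to H_2(M)$ is onto.
\end{prop}

We will replace the neighborhood of each surface by the following cap.

\begin{lem}\label{cap}
Let $D$ be a disk bundle of even Euler number $e$ over a closed oriented surface $\Sigma$ of genus $h\ge1$. There is a smooth block $Z$ with $\partial Z=\partial D$ and
\[
H_1(Z)=0,\qquad \sigma(Z)=\sigma(D),\qquad \chi(Z)=\chi(D)+12h+5|e|+20.
\]
It contains a $\pi_1$-injective copy of $U$. Given a spin structure on $D$, we may choose $Z$ so that the restriction to $\partial D$ extends over $Z$.
\end{lem}

\begin{proof}
Put $b=h+|e|/2+2$. Let $B$ and $C$ be closed oriented surfaces of genera $b$ and $2$. Write $D_B$ for the disk bundle over $B$ of Euler number $e$.

\emph{The first piece.} Choose a map $u\colon B\to C$ of degree $e/2$ that is constant on a one-holed torus $B_0\subset B$. If $e=0$, take a constant map. If $e\ne0$, pinch $B$ onto a surface of genus $|e|/2+1$, follow by a covering of $C$, and reflect if $e<0$.

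The graph of $u$ in $B\times C$ has self-intersection $(e/2)\chi(C)=-e$. Its exterior $Z_0$ is a bundle over $B$ whose fiber $C^\circ$ is $C$ minus a disk, and it is a product over $B_0$. Thus $Z_0$ is a block, and
\[
\partial Z_0=\partial D_B,\qquad \chi(Z_0)=6b-6,\qquad \sigma(Z_0)=\sigma(D_B)=\sigma(D).
\]

Let $c_1,\dots,c_4$ be disjoint parallel nonseparating curves in $B_0$. Let $\alpha_1,\dots,\alpha_4$ be simple closed curves in $C^\circ$ that form a basis of $H_1(C^\circ)$. The tori $c_i\times\alpha_i$ lie in the disjoint $\pi_1$-injective hypersurfaces $c_i\times C^\circ$. By Lemma \ref{drill1}, their exterior in $Z_0$ is a block.

\emph{The second piece.} Attach $b-h$ one-handles to $\Sigma\times\{1\}\subset\Sigma\times[0,1]$. This gives an oriented $3$-manifold $N$ with boundary components $\Sigma$ and $B$. Extend the bundle $D$ over $N$, and let $P$ be its circle bundle. Then $\partial P=\partial D\sqcup-\partial D_B$ and $\chi(P)=0$. The total space of the disk bundle over $N$ is a $5$-manifold bounded by the union of $P$, $D$ and $D_B$. The signatures of the last two cancel, so $\sigma(P)=0$.

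Choose a link in $N$ with $2b$ components that generate $H_1(N)$. By Myers' theorem we may assume that its exterior is irreducible with incompressible boundary. Its preimage in $P$ consists of $2b$ tori with trivial normal bundles, and their exterior is a block.

\emph{The sum.} Put $Z_1=P\cup_{\partial D_B}Z_0$. The group $H_1(Z_1)$ is generated by the $\alpha_i$, by lifts of the link components, and by the circle fiber of $P$. The fiber is null-homologous, since it bounds $C^\circ$. Apply Lemma \ref{sum} to the $2b+4$ tori, using $U$ for every plug, and kill the $\alpha_i$ and the lifts. The result $Z$ is a block with $H_1(Z)=0$ and $\sigma(Z)=\sigma(D)$. Also
\[
\chi(Z)=6b-6+2(2b+4)=10b+2=\chi(D)+12h+5|e|+20.
\]

\emph{Spin structures.} A spin structure on $D$ extends over the disk bundle on $N$, because only $1$-handles were attached. It restricts to a spin structure on $P$. A spin structure on $B\times C$ restricts to one on $Z_0$. Both induce the bounding structure on the circle fibers of $\partial D_B$. Their difference is therefore pulled back from $H^1(B;\Z/2)$, and it extends over $Z_0$. After changing the structure on $Z_0$ by this class, the two match. Lemma \ref{sum} finishes the proof.
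\end{proof}

\begin{proof}[Proof of Proposition \ref{killH1}]
Replace the neighborhood of each $\Sigma_i$ by the block of Lemma \ref{cap}. The result $M$ is a closed union of blocks, so it is aspherical. The group $H_1(M)$ is the first homology of the exterior modulo the homology of its boundary. Killing the meridians gives $H_1(X)$, and killing the remaining boundary classes gives zero. The formulas for $\chi$ and $\sigma$, and the smooth and spin assertions, follow from Lemma \ref{cap}.

Take a copy of $U$ in $M$, and let $T\subset\partial U$ be the linear torus spanning $A_U$. By Lemma \ref{drill1}, applied to the hypersurface $\partial U$, the exterior $V$ of $T$ is a block. Its boundary is $T^3$. Since $T$ is null-homologous, the middle map in
\[
H_2(V)\longrightarrow H_2(M)\xrightarrow{\ \cdot[T]\ }\Z\longrightarrow H_1(V)\longrightarrow0
\]
vanishes. So $H_1(V)\cong\Z$ is generated by the meridian, and $H_2(V)\to H_2(M)$ is onto. Removing $T^2\times D^2$ changes neither $\chi$ nor $\sigma$.
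\end{proof}

\section{Realizing the Signature}\label{sig}

We need two kinds of plugs. The first kind has small signature, and its Euler characteristic does not matter. The second kind has $\sigma/\chi$ close to $1/3$.

\subsection{Hyperbolized Manifolds}

\begin{prop}\label{small}
There are plugs $V_1$, $V_{16}$ and $V_8$, of signatures $1$, $16$ and $8$, with the following properties.
\begin{enumerate}
\item[(i)] $V_1$ is smooth and has a homology class of odd square.
\item[(ii)] $V_{16}$ is smooth and spin.
\item[(iii)] $V_8$ is spin, and is smooth outside one copy of $\Delta$.
\end{enumerate}
\end{prop}

We recall Gromov's oriented hyperbolization, following \cite[\S\S1 and 4c]{DJ}. It assigns to a pure $n$-dimensional simplicial complex $K$ a nonpositively curved polyhedron $\mathcal H(K)$, with these properties.
\begin{enumerate}
\item[(a)] $\mathcal H(K)$ is a union of copies of a fixed manifold with faces $X^n$, one for each $n$-simplex of the barycentric subdivision of $K$. These \emph{cells} are totally geodesic, hence $\pi_1$-injective. A family of cells meets exactly when the corresponding simplices do, and then the intersection is connected.
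\item[(b)] Links are preserved up to PL homeomorphism. If $K$ is a closed oriented PL manifold, so is $\mathcal H(K)$. Its stable tangent bundle is pulled back from $K$ by a map of degree one.
\item[(c)] Let $Y^n$ be the hyperbolization of the boundary of an $(n+1)$-simplex. A transposition of two vertices induces a reflection of $Y^n$. Its fixed set is totally geodesic, misses the interiors of the cells, and divides $Y^n$ into two connected halves. The cell $X^{n+1}$ is obtained from $Y^n\times S^1$ by cutting along one half of $Y^n\times\{1\}$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{small}]
Let $K$ be a triangulation of $\CP^2$, of a $K3$ surface with reversed orientation, or of the positive $E_8$ plumbing with its boundary coned off. In the first two cases put $X=\mathcal H(K)$. This is a smooth aspherical manifold of signature $1$ or $16$, and it is spin in the second case.

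In the third case $\mathcal H(K)$ has one singular point. Replace a small cone neighborhood of it by $\Delta$. This gives a closed aspherical spin manifold $X$ of signature $8$ \cite[\S5a]{DJ}. In all three cases we will find surfaces to which Proposition \ref{killH1} applies.

If a complex is simply connected, then the cells generate the first homology of its hyperbolization. This follows from (a) and the Mayer--Vietoris spectral sequence, because the nerve of the cells is homotopy equivalent to the complex. We apply this both to $K$ and to $Y^3$.

By (c), $H_1(X^3)$ is generated by two surfaces in the interior of $X^3$. One is $Y^2\times\{\theta\}$, with $\theta\ne1$. The other is $\gamma\times S^1$, where $\gamma$ is a component of the fixed set pushed into the uncut half. Both are $\pi_1$-injective, because they are so in $Y^2\times S^1$. Hence $H_1(Y^3)$ is generated by closed oriented $\pi_1$-injective surfaces $F_1,\dots,F_r$ of positive genus, each inside a cell of $Y^3$.

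In the cell $X^4$, consider the surfaces
\[
F_j\times\{\theta_j\}\subset Y^3\times\{\theta_j\},
\]
where the $\theta_j\ne1$ are distinct. Let $F\subset Y^3$ be a component of the fixed set, pushed slightly into the uncut half so that it misses all the $F_j$. Choose an essential simple closed curve $\delta\subset F$, and add the torus
\[
\delta\times S^1\subset F\times S^1
\]
to the list. By (c), the listed surfaces generate $H_1(X^4)$. The displayed hypersurfaces are aspherical and $\pi_1$-injective, and each misses the earlier surfaces.

Take these surfaces in every cell of $X$. They generate $H_1(X)$. By Lemma \ref{drill1} they have trivial normal bundles, and their exterior is a block. Proposition \ref{killH1} now gives the three plugs. A unimodular form of signature $1$ is odd, so (i) follows from the surjectivity on $H_2$.
\end{proof}

\subsection{Branched Covers}

Put $\xi=e^{\pi i/3}$ and $\Lambda=\Z[\xi]$. Consider on $\C^2$ the linear forms
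\[
\ell_1=x,\qquad \ell_2=y,\qquad \ell_3=x+y,\qquad \ell_4=x+\xi y.
\]
Since $\xi$ and $1-\xi$ are units, any two of these forms are coordinates for the lattice $\Lambda^2$.

Let $A_n=\C^2/(n\Lambda)^2$. For each $i$, the condition $\ell_i\in\Lambda$ defines a family of $n^2$ parallel tori in $A_n$, all in one homology class $t_i$. Tori from different families meet only at the $n^4$ points of $\Lambda^2/(n\Lambda)^2$. Each such point lies on one torus of each family, and each torus contains $n^2$ of the points.

Let $W_n$ be the blow-up of $A_n$ at these points. Write $E_p$ for the exceptional curves and $E$ for their sum. Let $D_i$ be the proper transform of the $i$-th family, and put $D=\sum_i D_i$. Then $D$ is a disjoint union of tori of self-intersection $-n^2$, and $[D_i]=n^2t_i-[E]$. The natural map $W_n\to W_1$ is an unbranched covering that respects $D$ and $E$.

We use two published results. First, $W_1\setminus D$ is a complex hyperbolic surface of finite volume, and $W_1$ is its toroidal compactification \cite{Hir}; see also \cite{DCS}.

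Second, Hummel--Schroeder \cite{HS} close a complex hyperbolic cusp with a metric of nonpositive curvature in which the added torus is totally geodesic. Their construction applies whenever the circle fibers of an embedded cusp cross-section are long enough. It changes the metric only by warping functions of the height, so it is invariant under the isometries of the cusp. Branching of order $d$ along the torus multiplies the length of the fibers by $d$.

Together these results give a number $d_0$ with the following property. For $d\ge d_0$, the manifold $W_1$ has a nonpositively curved orbifold metric with cone angle $2\pi/d$ along $D$, and $D$ is totally geodesic. The metric is invariant under the involution induced by $-1$. This involution fixes the exceptional curve pointwise, so that curve is totally geodesic too.

Now fix a power of two $d\ge\max(d_0,8)$, and let $n$ be a multiple of $2d$. Put $(m_1,m_2,m_3,m_4)=(1,1,1,d-3)$. Then
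\begin{equation}\label{root}
\sum_i m_i[D_i]=d\,\lambda,\qquad\text{where}\quad \lambda=\frac{n^2}{d}\sum_i m_it_i-[E].
\end{equation}
Choose a $d$-th root of $\mathcal O(\sum_i m_iD_i)$ with first Chern class $\lambda$. Let $\pi\colon X_n\to W_n$ be the associated normalized cyclic cover. The $m_i$ are prime to $d$, so $X_n$ is smooth and $\pi$ is totally ramified along $D$.

We write a tilde for reduced preimages. Each $\tilde E_p$ has genus $d-1$ and self-intersection $-d$. Each component of $\tilde D$ is a torus of self-intersection $-n^2/d$. Both self-intersections are even. The pulled back metric on $X_n$ is smooth and nonpositively curved, and all these surfaces are totally geodesic.

\begin{lem}\label{numbers}
The manifold $X_n$ is spin, and
\[
\chi(X_n)=dn^4,\qquad \sigma(X_n)=\tfrac13\bigl(1-4d^{-2}\bigr)\,dn^4.
\]
\end{lem}

\begin{proof}
We have $\chi(W_n)=n^4$ and $\chi(D)=0$, which gives $\chi(X_n)$. The canonical class is
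\[
K=\pi^*[E]+(d-1)\sum_i[\tilde D_i].
\]
Use $E^2=-n^4$, $E\cdot D=4n^4$, $D^2=-4n^4$ and $\pi^*[D_i]=d[\tilde D_i]$. With $w=1-1/d$ we get
\[
K^2=dn^4(-1+8w-4w^2)=dn^4(3-4d^{-2}).
\]
The signature is $(K^2-2\chi)/3$.

The tautological section of the root vanishes along $\sum_i m_i\tilde D_i$, so $\pi^*\lambda=\sum_i m_i[\tilde D_i]$. Since $d-1$ and all the $m_i$ are odd, $K\equiv\pi^*([E]+\lambda)\pmod 2$. This class is even by \eqref{root}, because $n^2/d$ is even.
\end{proof}

Let $R_0$, $R_2$ and $S$ be the components of $D$ given by $x=0$, $x=2$ and $\ell_4=0$. Consider the following set of $n^2+2$ points of $\Lambda^2/(n\Lambda)^2$:
\[
\mathcal P=\{(0,y):y\ne0\}\cup\{(1,0),(-1,0),(-1,1)\}.
\]

\begin{prop}\label{sparse}
The surfaces $\tilde R_2$, $\tilde S$ and $\tilde E_p$ for $p\in\mathcal P$ are pairwise disjoint, and they generate $H_1(X_n)$.
\end{prop}

\begin{proof}
At the points of $\mathcal P$ we have $x\ne2$ and $\ell_4\ne0$ modulo $n\Lambda$. This gives disjointness. Let $G\subset H_1(X_n)$ be the subgroup generated by the $H_1(\tilde E_p)$ with $p\in\mathcal P$. Write $q=(0,0)$.

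\emph{Step 1. The image of $H_1(\tilde E_q)$ lies in $G$.} Let $\tau$ be the real triangle in $\C^2$ with vertices $(0,0)$, $(1,0)$ and $(0,1)$. Its sides lie on lines of the first three families. On its interior, $\ell_1$, $\ell_2$ and $\ell_3$ take values in the interval $(0,1)$. The form $\ell_4$ maps $\tau$ homeomorphically onto the triangle with vertices $0,1,\xi$, which contains no other point of $\Lambda$.

The proper transform of $\tau$ in $W_n$ is therefore a hexagon. Three of its sides lie in $D$. The other three are arcs in the exceptional curves over the vertices. The hexagon meets $D$ only in the first three sides. Its complement in those sides is simply connected, so the hexagon has $d$ lifts to $X_n$. All the lifts agree over the sides in $D$, because $\pi$ is totally ramified.

Let $\alpha\subset E_q$ be the arc at the vertex $q$. Take any two lifts of $\alpha$, and subtract the boundaries of the corresponding lifts of the hexagon. The sides in $\tilde D$ cancel. So the difference of the two lifts of $\alpha$ is homologous to a sum of cycles in $\tilde E_{(1,0)}$ and $\tilde E_{(0,1)}$. It therefore lies in $G$.

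Now apply the same argument to the translate $\tau-(1,0)$, whose other vertices are $(-1,0)$ and $(-1,1)$. We get a second arc $\beta\subset E_q$ such that the difference of any two lifts of $\beta$ lies in $G$.

In the coordinate $y/x$ on $E_q$, we have $\alpha=[0,\infty]$ and $\beta=[-1,0]$. The four branch points are $\infty$, $0$, $-1$ and the nonreal point $-1/\xi$. The complement of $\alpha\cup\beta$ is an open disk containing one totally ramified branch point. Its preimage is again a disk. Hence the graph $\pi^{-1}(\alpha\cup\beta)$ carries $H_1(\tilde E_q)$. This graph has three vertices and $d$ edges over each arc, so its homology is generated by the differences above. This proves Step 1.

\emph{Step 2. The surfaces $\tilde R_0$ and $\tilde S$ generate $H_1(X_n)/G$.} The coordinate $x$ defines a holomorphic map $X_n\to\C/n\Lambda$, and $\tilde S$ is a section. A general fiber is connected, being a cover of a torus with points of total ramification.

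Away from finitely many fibers the map is a bundle with a section. The fundamental group of that part is generated by loops in one fiber and loops in the section, and it surjects onto $\pi_1(X_n)$. We may choose the fiber inside a neighborhood that retracts onto the fiber over $x=0$. The latter is
\[
\tilde R_0\cup\bigcup_{y}\tilde E_{(0,y)}.
\]
Each $\tilde E_{(0,y)}$ meets $\tilde R_0$ in one point, so the components generate the first homology of this fiber. By Step 1, all the $\tilde E_{(0,y)}$ contribute to $G$. This proves Step 2.

\emph{Step 3.} The map $H_1(X_n)\to H_1(A_n)\cong\Z^4$ kills $G$. It sends the four generators from Step 2 to a basis. Hence it induces an isomorphism $H_1(X_n)/G\cong H_1(A_n)$. The images of $\tilde R_2$ and $\tilde S$ generate $H_1(A_n)$, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Choose $d$ with $\frac13(1-4d^{-2})>c$. By Lemma \ref{drill2} and Proposition \ref{sparse}, we may apply Proposition \ref{killH1} to $X_n$ and the surfaces of Proposition \ref{sparse}. We obtain a closed smooth aspherical spin manifold $M_n$ with $H_1(M_n)=0$ and $\sigma(M_n)=\sigma(X_n)$. By \eqref{cost},
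\[
\chi(M_n)=dn^4+2\Bigl(32+\frac{5n^2}{d}\Bigr)+(n^2+2)(17d+8).
\]
As $n\to\infty$, the ratio $\sigma(M_n)/\chi(M_n)$ tends to $\frac13(1-4d^{-2})$.
\end{proof}

\subsection{Assembling the Models}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume $c>0$. Fix $c'$ with $c<c'<1/3$. The proof of Theorem \ref{main2}, with the last assertion of Proposition \ref{killH1}, gives a smooth spin plug $V$ with $\sigma(V)\ge c'\chi(V)>0$. Put $a=\sigma(V)$. By Rokhlin's theorem, $16$ divides $a$.

After reversing orientation, we may assume $\sigma(X)\ge0$. Regard $\ks(X)$ as $0$ or $1$, and write
\[
\sigma(X)-8\ks(X)=ka+r,\qquad k\ge0,\quad -8\le r<a.
\]
If the form of $X$ is even, then $\ks(X)\equiv\sigma(X)/8\pmod2$, so $16$ divides $r$. Form the following list of plugs.
\begin{enumerate}
\item[(i)] Take $k$ copies of $V$, and one copy of $V_8$ if $\ks(X)=1$.
\item[(ii)] If the form of $X$ is even, add $r/16$ copies of $V_{16}$.
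\item[(iii)] If it is odd, add $|r|$ copies of $V_1$, oriented according to the sign of $r$. Then add one further copy of each of $V_1$ and $-V_1$.
\end{enumerate}
The signatures in the list add up to $\sigma(X)$. The Euler characteristics add up to a number
\[
\chi_0\le\sigma(X)/c'+C,
\]
where $C$ does not depend on $X$. Since $\sigma(X)\le c\,b_2(X)$ and $c<c'$, we have $\chi_0<\chi(X)$ once $b_2(X)$ is large enough.

Each plug in the list has the Euler characteristic and signature of a closed oriented $4$-manifold. Hence $\chi_0\equiv\sigma(X)\equiv\chi(X)\pmod2$. Add $(\chi(X)-\chi_0)/2$ copies of $U$ to the list.

By Myers' theorem there is a link $L\subset S^3$, with one component for each plug in the list, whose exterior is irreducible with incompressible boundary. Apply Lemma \ref{sum} to the tori $S^1\times L\subset S^1\times S^3$, taking the class of the first factor on each torus. We obtain a closed aspherical manifold $M$ with
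\[
H_1(M)=0,\qquad \chi(M)=\chi(X),\qquad \sigma(M)=\sigma(X).
\]
If the form of $X$ is even, all the plugs are spin, and $M$ can be chosen spin. If it is odd, $M$ contains a class of odd square. If $\ks(X)=0$, then $M$ is smooth. Otherwise $M$ is smooth outside exactly one copy of $\Delta$, so $\ks(M)=1$.

The intersection forms of $M$ and $X$ are indefinite and unimodular, with the same rank, signature and parity. They are therefore isomorphic \cite[Chapter II]{MH}. Since $\pi_1(M)$ is perfect, the plus construction $M^+$ is a simply connected $4$-dimensional Poincar\'e complex with this form. By the Whitehead--Milnor classification \cite[Chapter V]{MH}, there is an oriented homotopy equivalence $M^+\to X$. The composite $M\to M^+\to X$ is the required map.
\end{proof}

\section{Examples}\label{app}

\begin{exm}
Fix an integer $s$. By Theorem \ref{main1}, all but finitely many closed simply connected $4$-manifolds of signature $s$ have aspherical models. In particular, for every $s$ there is a closed smooth aspherical $4$-manifold with $H_1=0$ and signature $s$.
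\end{exm}

\begin{exm}
Fix $\delta>0$. Let $X$ be a simply connected complex surface or symplectic $4$-manifold with
\[
1+\delta\le c_1^2/c_2\le3-\delta.
\]
Then $|\sigma(X)|\le\frac13(1-\delta)\chi(X)$. So $X$ has a smooth aspherical model, apart from finitely many homeomorphism types. The same models show that the ratios $\sigma/\chi$ of closed smooth aspherical spin $4$-manifolds with $H_1=0$ accumulate at every point of $[-\frac13,\frac13]$. To see this, apply Theorem \ref{main1} to even forms with signature divisible by $16$.
\end{exm}

\begin{exm}
The $K3$ surface has $|\sigma|/b_2=8/11$, so it lies outside our range. However, the manifold $\#_mK3\,\#\,\#_k(S^2\times S^2)$ has $|\sigma|=16m$ and $b_2=22m+2k$. For each $\delta>0$ it has a smooth aspherical model whenever $k\ge(13+\delta)m$ and $k$ is sufficiently large. Likewise $\#_p\CP^2\,\#\,\#_q\overline{\CP}{}^2$ has one whenever $\frac12+\delta\le p/q\le2-\delta$ and $p+q$ is sufficiently large.
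\end{exm}

\begin{thebibliography}{99}
\bibitem{Cap} P. Capovilla, \emph{Aspherical 4-manifolds with positive Euler characteristic and their geography}, arXiv:2511.15577.
\bibitem{DJ} M. Davis and T. Januszkiewicz, \emph{Hyperbolization of polyhedra}, J. Differential Geom. 34 (1991).
\bibitem{DCG} L. Di Cerbo and M. Golla, \emph{The signature of geometrically decomposable aspherical 4-manifolds}, arXiv:2306.15501.
\bibitem{DCS} L. Di Cerbo and M. Stover, \emph{Classification and arithmeticity of toroidal compactifications with $3\bar c_2=\bar c_1^2=3$}, Geom. Topol. 22 (2018).
\bibitem{Edm} A. Edmonds, \emph{Aspherical 4-manifolds of odd Euler characteristic}, Proc. Amer. Math. Soc. 148 (2020).
\bibitem{FS} R. Fintushel and R. Stern, \emph{Knots, links, and 4-manifolds}, Invent. Math. 134 (1998).
\bibitem{Fr} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).
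\bibitem{Gom} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).
\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse Theory}, Springer, 1988.
\bibitem{Hir} F. Hirzebruch, \emph{Chern numbers of algebraic surfaces: an example}, Math. Ann. 266 (1984).
\bibitem{HS} C. Hummel and V. Schroeder, \emph{Cusp closing in rank one symmetric spaces}, Invent. Math. 123 (1996).
\bibitem{Iv} D. Ivan\v si\'c, \emph{Hyperbolic structure on a complement of tori in the 4-sphere}, Adv. Geom. 4 (2004).
\bibitem{KT} D. Kan and W. Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology 15 (1976).
\bibitem{Luo} F. Luo, \emph{The existence of $K(\pi,1)$ 4-manifolds which are rational homology 4-spheres}, Proc. Amer. Math. Soc. 104 (1988).
\bibitem{Ma} L. Ma, \emph{Fiber sum formulae for the Casson--Seiberg--Witten invariant of integral homology $S^1\times S^3$}, arXiv preprint, 2019.
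\bibitem{MH} J. Milnor and D. Husemoller, \emph{Symmetric Bilinear Forms}, Springer, 1973.
\bibitem{My} R. Myers, \emph{Excellent 1-manifolds in compact 3-manifolds}, Math. Proc. Cambridge Philos. Soc. 114 (1993).
\bibitem{OAI} OpenAI, \emph{The Singer conjecture in dimension four}, preprint, 2026.
\bibitem{RT} J. Ratcliffe and S. Tschantz, \emph{Some examples of aspherical 4-manifolds that are homology 4-spheres}, Topology 44 (2005).
\bibitem{RU} X. Roulleau and G. Urz\'ua, \emph{Chern slopes of simply connected complex surfaces of general type are dense in $[2,3]$}, Ann. of Math. 182 (2015).
\bibitem{Sar} H. Saratchandran, \emph{Finite volume hyperbolic complements of 2-tori and Klein bottles in closed smooth simply connected 4-manifolds}, New York J. Math. 24 (2018).
\end{thebibliography}

\end{document}
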